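# The sharp time regularity for parabolic equations on evolving spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variational theory of parabolic equations on evolving Hilbert spaces assumes that the inner product is differentiable in time. We determine how much regularity is needed. Let the inner product and the elliptic form have moduli of continuity $\mu$ and $\alpha$, either equal or mildly regular. The Cauchy problem is well posed for all such coefficients if and only if $\int_0^1\mu(h)\alpha(h)h^{-3/2}dh<\infty$. For the heat equation on an evolving manifold, the critical Hölder exponent of the metric is therefore $1/4$. When the integral converges we also prove two-sided Gaussian bounds and Nash's Hölder estimate, for metrics that are only measurable in space. When it diverges, uniqueness fails and heat can concentrate in finite time, already on an evolving circle.

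## 1. Introduction

### Setting

Let $V\subset H$ be real separable Hilbert spaces, with $V$ dense and $\|\cdot\|_H\le\|\cdot\|_V$. We do not identify $H$ with $H^*\subset V^*$.

Alphonse, Elliott and Stinner [AES] consider evolving spaces $V(t)=\phi_tV$ and $H(t)=\phi_tH$. Put $\langle M(t)x,y\rangle=(\phi_tx,\phi_ty)_{H(t)}$. After pulling back, and allowing a lower order term $B$, their equations $\dot v+Av=f$ and $\dot u+\Lambda u+Au=f$ become

$$Mv'+Av+Bv=f,\tag{N}$$
$$(Mu)'+Au+B^*u=f.\tag{C}$$

We work on $[0,1]$ and assume:

**(H)** The families $M(t):H\to H^*$, $A(t):V\to V^*$ and $B(t):V\to H^*$ are weakly measurable, with norms at most $\nu^{-1}$. Moreover $\langle Mx,x\rangle\ge\nu\|x\|_H^2$, $\langle Ax,x\rangle\ge\nu\|x\|_V^2$, and $M(t)$ is symmetric.

The term $B$ covers forms that only satisfy Gårding's inequality. The model problems, on a closed connected Riemannian manifold $\mathcal M$ of dimension $d$, are

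$$\rho\,\partial_tv=\operatorname{div}(a\nabla v),\qquad \partial_t(\rho u)=\operatorname{div}(a\nabla u).\tag{1}$$

Here $H=L^2$, $V=H^1$, and the scalar $\rho$ and the symmetric tensor $a$ are measurable with $\nu\le\rho,a\le\nu^{-1}$. If $\rho$ is the volume density of a metric $g(t)$ and $a=\rho g^{-1}$, these are $\partial_tv=\Delta_{g(t)}v$ and the conservative heat equation of an evolving surface. No spatial regularity is assumed. (If $\rho$ is uniformly Lipschitz in space, one can divide by it and the question disappears.)

### Previous results

* Lions [L] treats constant $M$ and measurable $A$. The theory of [AES], and its extension to Banach spaces [ACDE], requires a bounded time derivative of $M$.
* Kopfer and Sturm [KS] construct heat kernels on evolving metric measure spaces whose metric and measure are log-Lipschitz in time. For smooth metrics, Choi, Gao, Haslhofer and Sigal [CGHS] prove energy estimates that depend only on an upper bound for $\partial_t\log\rho$.
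* Achache and Ouhabaz [AO] solve (N), with maximal regularity, for continuous $M$, provided the modulus $\alpha$ of $A$ satisfies $\int_0^1\alpha(h)h^{-3/2}dh<\infty$. For a general evolving metric this requires a Hölder exponent above $1/2$, which is the best exponent I know of.
* Chen and Safonov [CS] show that the Harnack and Hölder estimates for (1) fail if only ellipticity is assumed, because oscillating coefficients generate a drift. Huang and Kumagai [HK] give related examples for random walks.

The exponent $1/2$ is critical for the different question of maximal regularity [F, Ni].

### Results

A *modulus* is a continuous nondecreasing function $\omega$ on $[0,1]$ that vanishes exactly at $0$ and has $\omega(h)/h$ nonincreasing. It is *regular* if $\omega(h)/h^\gamma$ is nondecreasing for some $\gamma>0$. A pair $(\mu,\alpha)$ of moduli is *admissible* if both are regular or if $\mu=\alpha$. We consider the conditions

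$$\|M(t)-M(s)\|\le\mu(|t-s|),\qquad\|A(t)-A(s)\|\le\alpha(|t-s|),\tag{2}$$
$$\int_0^1\frac{\mu(h)\alpha(h)}{h^{3/2}}\,dh<\infty.\tag{D}$$

Since $M'$ need not exist, we define solutions through the averages $z_h(t)=h^{-1}\int_{t-h}^tz$.

**Definition.** A function $v\in C([0,1];H)\cap L^1(0,1;V)$ solves (N) if, for every $\delta>0$,
$$r_h:=M\partial_tv_h+(Av+Bv-f)_h\to0\quad\text{in }L^1(\delta,1;H^*)\text{ as }h\to0.$$
A function $u\in L^1(0,1;H)$ with $Mu\in C([0,1];V^*)$ solves (C) if $u_h(t)\in V$ for a.e. $t$ and, for every $\delta>0$,
$$\tilde r_h:=\partial_t(Mu)_h+Au_h+(B^*u-f)_h\to0\quad\text{in }L^1(\delta,1;V^*).$$

This extends the usual notions. Every variational solution $u\in L^2(V)$ of (C) qualifies. If $M$ is Lipschitz, a variational solution of (N) has $r_h(t)=h^{-1}\int_{t-h}^tM'(s)(v(s)-v(t-h))\,ds\to0$.

**Theorem 1 (well-posedness).** Assume (H) and (2), with an admissible pair satisfying (D).

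(a) For $v_0\in H$ and $f\in L^1(H^*)$, (N) has a unique solution with $v(0)=v_0$, and
$$\|v\|_{C([0,1];H)}+\|v\|_{L^2(V)}\le C(\|v_0\|_H+\|f\|_{L^1(H^*)}).$$

(b) For $u_0\in H$ and $f\in L^2(V^*)$, (C) has a unique solution with $(Mu)(0)=M(0)u_0$. It is continuous in $H$, and
$$\|u\|_{C([0,1];H)}\le C(\|u_0\|_H+\|f\|_{L^2(V^*)}).$$

(c) The Galerkin approximations converge to these solutions weakly in $H$ at every time. So do the solutions for coefficients $M_j\to M$, $A_j\to A$ that converge uniformly and satisfy the same hypotheses, such as mollifications in time.

The constant $C$ depends only on $\nu,\mu,\alpha$.

**Theorem 2 (Gaussian and Hölder bounds).** Suppose that $\rho$ and $a$, as maps $[0,1]\to L^\infty(\mathcal M)$, have admissible moduli $\mu,\alpha$ satisfying (D). Then the propagator $P(t,s)$ of the first equation in (1) has a kernel $p$ satisfying, for a.e. $x,y$,
$$\frac{e^{-C\operatorname{dist}(x,y)^2/(t-s)}}{C(t-s)^{d/2}}\le p(t,x;s,y)\le\frac{Ce^{-\operatorname{dist}(x,y)^2/(C(t-s))}}{(t-s)^{d/2}}.$$
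Also $[P(t,s)f]_{C^\kappa}\le C(t-s)^{-\kappa/2}\|f\|_\infty$. The constants $C$ and $\kappa>0$ depend only on $\mathcal M,\nu,\mu,\alpha$.

**Theorem 3 (necessity of (D)).** Let $(\mu,\alpha)$ be an admissible pair violating (D), and let $0<\eta<1/2$. Each of the following occurs on $\mathbb T=\mathbb R/2\pi\mathbb Z$ for some continuous $\rho,a$ with $|\rho-1|,|a-1|\le\eta$ and time moduli $\eta\mu,\eta\alpha$. If $\mu=\alpha$, one can take $a=1/\rho$.

(a) The equation $\rho v_t=(av_x)_x$ has a nonzero bounded solution $v\in C([0,1];L^2)\cap L^2(H^1)$ with $v(0)=0$. The coefficients and $v$ are smooth for $t>0$.

(b) The equation $(\rho u)_t=(au_x)_x$ has a nonzero solution $u\in L^2(L^\infty)$ with zero initial value.

(c) The solution of $(\rho u)_t=(au_x)_x$ with $u(0)=1$ is smooth for $t<1$, and $\|u(t)\|_{L^p}\to\infty$ as $t\to1$ for every $p>1$.

The case $a=1/\rho$ is the heat equation of the metric $\rho^2dx^2$. This metric is induced by the moving circle $\Phi_t(x)=R\exp(iR^{-1}\int_0^x\rho)$, where $2\pi R(t)=\int_{\mathbb T}\rho$. Products with flat tori give examples in every dimension.

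**Corollary.** Let $\omega$ be any modulus and $d\ge1$. The heat equation is well posed for all uniformly elliptic evolving metrics on closed $d$-manifolds with $\|g(t)-g(s)\|_{L^\infty}\le\omega(|t-s|)$ if and only if
$$\int_0^1\omega(h)^2h^{-3/2}\,dh<\infty .$$
In particular, every Hölder exponent above $1/4$ suffices, and $1/4$ does not.

Theorem 1(b) does not assert $u\in L^2(V)$. That conclusion, which [AES] obtain for measurable $A$, has its own threshold.

**Theorem 4.** Assume (H), and let $M$ be Hölder continuous with exponent $\theta>1/2$. For $u_0\in H$ and $f\in L^2(V^*)$ there is a unique $u\in L^2(V)$ with $Mu\in H^1(V^*)$ that satisfies (C) and $(Mu)(0)=M(0)u_0$. Moreover $\|u\|_{L^2(V)}\le C(\|u_0\|_H+\|f\|_{L^2(V^*)})$. Existence can fail for $\theta=1/2$.

**Borrowed ideas.** We use freezing of coefficients as in [AO], Young's dyadic estimate [Y], and Davies' weights and the chaining argument as presented in [FS]. The definition of solution is inspired by Davie [Da]. The counterexample uses the drift mechanism of [CS], accumulated over many lacunary waves; such waves also appear in [Ni]. The threshold is analogous to the Young threshold $-1/2$ for distributional drifts [FIR].

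## 2. Estimates independent of dimension

### 2.1 Normalising the moduli

If $\mu=\alpha=\omega$ satisfies (D), replace $\omega$ by $\sup_{0<r\le1}r^{-1/8}\omega(rh)$. This is a regular modulus. It satisfies (D) because its square is at most $\sum_{j\ge0}2^{(j+1)/4}\omega(2^{-j}h)^2$.

We may therefore assume that $\mu$ and $\alpha$ are regular with a common exponent $\gamma\le1/3$. Adding $h^{(1-\gamma)/2}$ to both preserves this and (D), so we may also assume
$$h^{(1-\gamma)/2}\le\mu(h),\alpha(h)\le Ch^\gamma.$$
Extend both as constants for $h\ge1$, and set
$$\varepsilon=\frac\gamma2,\qquad\sigma(h)=h\int_h^\infty\frac{\alpha(r)}{r^{3/2}}dr,\qquad D(h)=\int_0^h\frac{\mu(r)\sigma(r)}{r^2}dr.$$
Since $\int_0^r\mu(h)h^{-1}dh\le\mu(r)/\gamma$ for $r\le1$, Fubini's theorem and (D) show that $D$ is finite. Hence $D(h)\to0$ as $h\to0$.

The function $\sigma(h)/h$ is nonincreasing and $\sigma(h)/h^{1/2}$ is nondecreasing. For $h\le1$ we have
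$$\sigma(h)\ge h^{1/2}\alpha(h)\ge h^{1-\varepsilon},\qquad\mu(h)\sigma(h)\le hD(h),\qquad\mu(h)\le h^\varepsilon D(h).\tag{3}$$
Define $\tilde\sigma$ and $\tilde D$ by exchanging $\mu$ and $\alpha$.

**Lemma 5.** Let $X,Y$ be Hilbert spaces and $\tau\le1$. Let $K:[0,\tau]\to\mathcal L(X,Y)$ have modulus $\mu$. Let $z:[0,\tau]\to X$ be absolutely continuous, with $\|z(t)-z(s)\|\le Nt^{\varepsilon-1}\sigma(t-s)$ for $s<t$. Then $R(s,t)=\int_s^t(K(t)-K(r))z'(r)\,dr$ satisfies
$$\|R(s,t)\|\le CNt^{\varepsilon-1}(t-s)D(t-s).$$

*Proof.* For $s<m<t$,
$$R(s,t)=R(s,m)+R(m,t)+(K(t)-K(m))(z(m)-z(s)).\tag{4}$$
Put $h=t-s$ and $h_n=2^{-n}h$, and bisect repeatedly. The midpoints $m$ introduced at step $n$ satisfy
$$\sum m^{\varepsilon-1}\le h_n^{-1}\int_s^tr^{\varepsilon-1}dr\le Ch_n^{-1}ht^{\varepsilon-1}.$$
Their total contribution is thus at most $CNht^{\varepsilon-1}\mu(h_n)\sigma(h_n)/h_n$. Also $\sum_{n\ge1}\mu(h_n)\sigma(h_n)/h_n\le2D(h)$. The $R$-terms left after step $n$ total at most $\mu(h_n)\int_s^t\|z'\|$, which tends to $0$. ∎

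### 2.2 A symmetry

Let **(H′)** denote (H) with the symmetry assumption weakened to "$M(t)$ or $A(t)$ is symmetric". If $u$ solves (C), then $w=Mu$ solves
$$A^{-1}w'+M^{-1}w+A^{-1}B^*M^{-1}w=A^{-1}f.\tag{5}$$
This is an equation of type (N) for the spaces $\tilde V=H^*\subset\tilde H=V^*$. It satisfies (H′) with a smaller $\nu$, and its moduli are $(C\alpha,C\mu)$.

The correspondence respects our definition of solution. Indeed, with $g=B^*u-f$, the residual of (5) is
$$A^{-1}\tilde r_h+(A^{-1}g)_h-A^{-1}g_h,$$
and the last difference has $V$-norm at most $C\alpha(h)(\|g\|_{V^*})_h$.

### 2.3 The main estimate

For the rest of Section 2, **$V$ is finite dimensional**, so (N) and (C) are ordinary differential equations. We assume (H′). Constants depend only on $\nu,\mu,\alpha$. Write $X_0=H$ and $X_1=V$, and for $\theta\in[0,1]$ put
$$S_\theta(r)=e^{-rM(\theta)^{-1}A(\theta)},\qquad E_\theta(r)=S_\theta(r)M(\theta)^{-1}.$$

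After complexification, the numerical ranges of $M(\theta)$ and $A(\theta)$ lie in the sector $|\arg z|\le\arccos\nu^2$, and one of them is real. So there are $c,\delta>0$ such that
$$|\langle(zM(\theta)+A(\theta))x,\bar x\rangle|\ge c(|z|\|x\|_H^2+\|x\|_V^2)\qquad\text{for }|\arg z|\le\tfrac\pi2+\delta.$$
Hence $\|(zM(\theta)+A(\theta))^{-1}\|_{X_j^*\to X_i}\le C|z|^{-1+(i+j)/2}$ in this sector. Laplace inversion along the usual sectorial contour gives
$$\|E_\theta^{(k)}(r)\|_{X_j^*\to X_i}\le Cr^{-k-(i+j)/2}\qquad(i,j\in\{0,1\},\ k\le2).\tag{6}$$
The resolvent identity, and the formula $S_\theta'=-E_\theta A(\theta)$, give respectively
$$\|S_\theta(r)-S_t(r)\|_{H\to X_i}\le C|\theta-t|^\gamma r^{-i/2},\qquad\|S_\theta(r)x-x\|_H\le Cr^{1/2}\|x\|_V.\tag{7}$$

**Proposition 6.** For $s\le t'<t$, $\theta\in[0,1]$ and $i=0,1$, the propagator $P(t,s)$ of (N) satisfies
$$\|P(t,s)-S_\theta(t-s)\|_{H\to X_i}\le C(t-s+|\theta-t|)^\varepsilon(t-s)^{-i/2},\tag{8}$$
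$$\|P(t,s)-P(t',s)\|_{H\to H}\le C(t-s)^{\varepsilon-1}\sigma(t-t').\tag{9}$$

*Proof.* It suffices to treat $t-s\le\tau$ for a small fixed $\tau$. On longer intervals, composition bounds $\|P(t,s)\|_{H\to X_i}$, which gives (8). Then (9) follows by restarting at $t-\tau$, or is trivial if $t-t'>\tau$. By (7) we may take $\theta=t$, and by translation the initial time is $0$.

Let $v(t)=P(t,0)x$ with $\|x\|_H=1$. Since $v$ is Lipschitz, the numbers
$$N=\sup_{0\le s<t\le\tau}\frac{t^{1-\varepsilon}\|v(t)-v(s)\|_H}{\sigma(t-s)},\qquad N_1=\sup_{t\le\tau}t^{1/2}\|v(t)\|_V$$
are finite. Fix $t\le\tau$ and write $E=E_t$. Let $R$ be as in Lemma 5 with $K=M$ and $z=v$, so that
$$\|R(s,t)\|_{H^*}\le q\,(t-s),\qquad q:=CND(\tau)t^{\varepsilon-1}.$$
Freeze the coefficients at $t$. For $t'\le t$, Duhamel's formula gives $v(t')=S_t(t')x+I_1(t')+I_2(t')+I_3(t')$, where
$$\begin{aligned}
I_1(t')&=-\int_0^{t'}E(t'-s)\,\partial_sR(s,t)\,ds,\\
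I_2(t')&=\int_0^{t'}E(t'-s)(A(t)-A(s))v(s)\,ds,\\
I_3(t')&=-\int_0^{t'}E(t'-s)B(s)v(s)\,ds.
\end{aligned}$$

*Size.* Integration by parts gives $I_1(t)=E(t)R(0,t)-\int_0^tE'(t-s)R(s,t)\,ds$. By (6), the $X_i$-norms of $I_1(t)$, $I_2(t)$, $I_3(t)$ are at most $Cqt^{1-i/2}$, $CN_1t^{\gamma-i/2}$, $CN_1t^{(1-i)/2}$ respectively. Thus
$$\|v(t)-S_t(t)x\|_{X_i}\le C(N+N_1)t^{\varepsilon-i/2},\tag{10}$$
$$N_1+\sup_{[0,\tau]}\|v\|_H\le C+C\tau^\varepsilon(N+N_1).\tag{11}$$

*Increments.* Let $t'=t-h$. If $h>t/4$, then $t^{\varepsilon-1}\sigma(h)\ge1/4$, and we bound the increment by (11). Suppose now that $h\le t/4$. The free term changes by at most $Ch/t\le Ct^{\varepsilon-1}\sigma(h)$. For $s\le t-2h$, the kernel $\Delta(s)=E(t-s)-E(t'-s)$ satisfies
$$\|\Delta(s)\|_{X_j^*\to H}\le Ch(t-s)^{-1-j/2},\qquad\|\Delta'(s)\|_{H^*\to H}\le Ch(t-s)^{-2}.$$

Split all integrals at $s=t-2h$. First,
$$\|I_2(t)-I_2(t')\|_H\le CN_1\Big(\frac{h^{1/2}\alpha(h)}{t^{1/2}}+h\int_{2h}^t\frac{\alpha(r)\,dr}{r^{3/2}(t-r)^{1/2}}\Big)\le CN_1t^{-1/2}\sigma(h).$$
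The same bound holds for $I_3$, where $\alpha(r)$ is replaced by $r^{1/2}\le\alpha(r)$.

For $I_1$ we integrate by parts. The integral against $\Delta$ over $[0,t-2h]$ is at most $Cqh\log(1/h)$. The integral against $E(t-s)$ over $[t-2h,t]$ is at most $Cqh$. For the integral against $E(t'-s)$ over $[t-2h,t']$, use the primitive
$$G(s)=R(s,t)-R(t',t)=R(s,t')+(M(t)-M(t'))(v(t')-v(s)).$$
By Lemma 5, (3) and the monotonicity of $\sigma(r)/r^{1/2}$,
$$\|G(s)\|_{H^*}\le Cq(t'-s)+CNt^{\varepsilon-1}\mu(h)\sigma(t'-s)\le Cq\,h^{1/2}(t'-s)^{1/2}.$$
So this integral is also at most $Cqh$. Since $h\log(1/h)\le C\sigma(h)$, we have proved
$$N\le C+CN_1+C(D(\tau)+\tau^\varepsilon)N.$$
Together with (11), this gives $N+N_1\le C$ for small $\tau$. That is (9), and (10) gives (8). ∎

**Corollary 7.** Assume (H), still in finite dimension. Then the estimates of Theorem 1(a) and (b) hold. Moreover
$$\|v(t)-S_s(t-s)v(s)\|_H\le C(t-s)^\varepsilon\|v(s)\|_H+C\|f\|_{L^1(s,t;H^*)},\tag{12}$$
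and the same holds for $u$ with $\|f\|_{L^2(s,t;V^*)}$. Finally,
$$\|r_h(t)\|_{H^*}\le CD(h)k(t),\qquad\|\tilde r_h(t)\|_{V^*}\le C\tilde D(h)\tilde k(t)+C\alpha(h)(\|u\|_H+\|f\|_{V^*})_h(t).\tag{13}$$
Here $k(t)=t^{\varepsilon-1}\|v_0\|_H+\int_0^t(t-s)^{\varepsilon-1}\|f(s)\|_{H^*}ds$, and $\tilde k$ is defined in the same way from $u_0$ and $\|f\|_{V^*}$. Both functions are integrable.

*Proof.* Since $M(s)$ is symmetric, the energy identity gives $\int_0^\infty\|S_s(r)x\|_V^2dr\le C\|x\|_H^2$. With (8) we get
$$\sup_t\|P(t,s)x\|_H+\|P(\cdot,s)x\|_{L^2(s,1;V)}\le C\|x\|_H.$$
Duhamel's formula now gives the estimate in (a), and (12).

Let $Q(t,s)$ be the propagator of $w=Mu$ in (C). Its transpose is the propagator of (N) for the time-reversed coefficients $M^*,A^*,B$. Hence $Q(t,s)$ is bounded on $H^*$, and
$$\Big\|\int_s^tQ(t,r)f(r)\,dr\Big\|_{H^*}\le C\|f\|_{L^2(s,t;V^*)}.$$
By (8), $Q(t,s)$ is within $C(t-s)^\varepsilon$ of $M(s)S_s(t-s)M(s)^{-1}$. This gives the estimate in (b), and (12) for $u$.

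Next, $hr_h(t)=\int_{t-h}^t(M(t)-M(r))v'(r)\,dr$. Insert Duhamel's formula and apply Lemma 5 to each trajectory $P(\cdot,s)x$, using (9). The one remaining term is
$$\int_{t-h}^t(M(t)-M(s))M(s)^{-1}f(s)\,ds.$$
It is controlled by $\mu(t-s)\le hD(h)(t-s)^{\varepsilon-1}$, which follows from (3). This proves the first bound in (13), using only (H′). Applying that bound to (5) proves the second. ∎

## 3. Proof of Theorem 1

Let $V_n\subset V$ be increasing finite dimensional subspaces with dense union. Restricting the forms to $V_n$, equipped with the two induced norms, gives operators $M_n,A_n,B_n$ that satisfy the same hypotheses.

### Existence

Let $v_n$ and $u_n$ be the Galerkin solutions whose initial values are the $H$-orthogonal projections of $v_0$ and $u_0$. Corollary 7 holds uniformly in $n$.

Both sequences are equicontinuous in $H$. At a time $t_0>0$, use (12) with $s$ slightly below $t_0$, together with $\|S_s'(r)\|_{H\to H}\le C/r$. At $t_0=0$, use (12) and (7), and approximate the initial value by an element of some $V_m$.

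Along a subsequence, therefore, $v_n(t)\rightharpoonup v(t)$ and $u_n(t)\rightharpoonup u(t)$ in $H$ for every $t$, and $v_n\rightharpoonup v$ in $L^2(V)$. The limits are continuous in $H$ and satisfy the stated estimates. For fixed $h$ and a.e. $t$, (13) and the coercivity of $A_n$ bound $(u_n)_h(t)$ in $V$. So it converges weakly in $V$ to $u_h(t)$.

Test (13) with an element of $V_m$ and let $n\to\infty$. By density, the residuals of $v$ and $u$ obey the same bounds, with $\|u\|_H$ replaced by its uniform bound. Hence $v$ and $u$ are solutions.

### Uniqueness

By Section 2.2 it suffices to treat (N) under (H′). Let $v$ be a solution with $f=0$ and $v(0)=0$. Fix $0<t_0<t_1<t_2\le1$ and $g\in H^*$ of norm one. For $t\le t_2$ set
$$w_n(t)=P_n(t_2,t)^*(g|_{V_n}),\qquad u_n=(M_n^*)^{-1}w_n.$$
Then $\|u_n\|_H\le C$ and $w_n'=(A_n+B_n)^*u_n$.

*Bounds for the dual solution.* In reversed time, $w_n$ solves an equation of the form (5). Apply (9) to it. Then apply Lemma 5 with $K=(A_n^*)^{-1}$ to integrate the identity $u_n=(A_n^*)^{-1}(w_n'-B_n^*u_n)$. This gives
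$$\Big\|\int_s^tu_n\Big\|_V\le C(t_2-s)^{\varepsilon-1}\tilde\sigma(t-s).\tag{14}$$
Apply Lemma 5 once more in reversed time, with $z=\int u_n$ and $K=A^*:V\to V^*$:
$$\Big\|\int_s^t(A(r)-A(s))^*u_n(r)\,dr\Big\|_{V^*}\le C(t_2-s)^{\varepsilon-1}(t-s)\tilde D(t-s).\tag{15}$$
In particular, the primitives of $A^*u_n$ are uniformly bounded in $V^*$ on $[t_0,t_1]$. Hence the functionals
$$\ell_n(z)=\int_{t_0}^{t_1}\langle Mz'+Az+Bz,u_n\rangle\,dt$$
are uniformly bounded on $W^{1,1}(t_0,t_1;V)$.

If $z$ is $V_n$-valued, then $\ell_n(z)=[\langle Mz,u_n\rangle]_{t_0}^{t_1}$. Projecting $V$-orthogonally onto $V_n$, we deduce that for every fixed $z\in W^{1,1}(t_0,t_1;V)$,
$$\ell_n(z)-[\langle Mz,u_n\rangle]_{t_0}^{t_1}\to0\qquad(n\to\infty).\tag{16}$$

*Testing.* Take $z=v_h$ with $h<t_0$. Then
$$Mz'+Az+Bz=r_h+\big(Bv_h-(Bv)_h\big)+\frac1h\int_{t-h}^t(A(t)-A(s))v(s)\,ds.$$
The first two terms tend to $0$ in $L^1(t_0,t_1;H^*)$. By Fubini's theorem, the third contributes to $\ell_n(v_h)$ the amount
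$$\frac1h\int_{t_0-h}^{t_1}\Big\langle\int_{[s,s+h]\cap[t_0,t_1]}(A(t)-A(s))^*u_n(t)\,dt,\ v(s)\Big\rangle ds.$$
By (14), (15) and $\alpha(h)\tilde\sigma(h)\le h\tilde D(h)$, its absolute value is at most $C(t_2-t_1)^{\varepsilon-1}\tilde D(h)\|v\|_{L^1(V)}$. So $\sup_n|\ell_n(v_h)|\to0$ as $h\to0$.

Let $u^{t_2}$ be a weak limit point of $u_n(t_1)$ in $H$. In (16), let $n\to\infty$ along the corresponding subsequence, then $h\to0$, then $t_0\to0$. We obtain
$$\langle M(t_1)v(t_1),u^{t_2}\rangle=0.$$
For $\varphi\in V_m$, (7) and (8) give
$$|\langle M(t_1)\varphi,u^{t_2}\rangle-\langle g,\varphi\rangle|\le C(t_2-t_1)^\varepsilon\|\varphi\|_V.$$
Since $\|u^{t_2}\|_H\le C$, it follows that $M(t_1)^*u^{t_2}\rightharpoonup g$ as $t_2\downarrow t_1$. Thus $\langle g,v(t_1)\rangle=0$ for every $g$, and $v=0$.

### Convergence

By uniqueness, the full Galerkin sequences converge. The energy, equicontinuity and residual bounds above are uniform over all coefficients with the given $\nu,\mu,\alpha$. The same compactness argument and uniqueness therefore give the rest of (c). ∎

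## 4. Proof of Theorem 2

Let $T_\theta(r)$ be the heat semigroup of $\rho(\theta)^{-1}\operatorname{div}(a(\theta)\nabla)$. We use the Nash–Aronson theory for time-independent measurable coefficients [SC]. Uniformly in $\theta$ and $0<r\le1$, the kernel of $T_\theta(r)$ has two-sided Gaussian bounds, and $[T_\theta(r)f]_{C^\kappa}\le Cr^{-\kappa/2}\|f\|_\infty$ for all small $\kappa>0$.

By uniqueness, $P(t,r)P(r,s)=P(t,s)$. The operators $P(t,s)$ preserve positivity: this is classical for coefficients smooth in time, and it passes to the limit by Theorem 1(c).

**Step 1: weighted $L^2$ bounds.** For a Lipschitz function $\psi$ and an operator $T$, write $T^\psi=e^\psi Te^{-\psi}$. Let $s<t$ and $\theta$ lie in an interval of length $\ell^2\le1$.

Suppose $|\nabla\psi|\le4/\ell$. Rescale time by $\ell^2$ and give $V$ the norm $(\|v\|_2^2+\ell^2\|\nabla v\|_2^2)^{1/2}$. The conjugated equation has the elliptic form
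$$\ell^2\int a(\nabla v-v\nabla\psi)\cdot(\nabla w+w\nabla\psi).$$
This form is bounded, satisfies Gårding's inequality and has modulus $C\alpha$, uniformly in $\ell$ and $\psi$. Theorem 1 therefore bounds $P(t,s)^\psi$ and $T_\theta(t-s)^\psi$ on $L^2$.

Without weights, (8) passes to the Galerkin limit and gives $\|P(t,s)-T_\theta(t-s)\|_{2\to2}\le C\ell^{2\varepsilon}$. (The zeroth order term that makes $A$ coercive changes the semigroup by $O(\ell^2)$.) The three lines theorem now yields
$$\|(P(t,s)-T_\theta(t-s))^\psi\|_{2\to2}\le C\ell^\varepsilon\qquad\text{if }|\nabla\psi|\le2/\ell.\tag{17}$$

**Step 2: from $L^2$ to $L^\infty$.** Define
$$|f|_\ell=\sup_x\ell^{-d/2}\|e^{-\operatorname{dist}(x,\cdot)/\ell}f\|_2.$$
Then $|f|_\ell\le\min(C\|f\|_\infty,\ell^{-d/2}\|f\|_2)$ and $|f|_{\ell/2}\le C|f|_\ell$. The Gaussian upper bound for $T_\theta$ gives
$$\|T_\theta(r)^\psi f\|_\infty\le C|f|_\ell\qquad\text{if }\ell^2/8\le r\le\ell^2\text{ and }|\nabla\psi|\le1/\ell.\tag{18}$$

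Now let $\ell^2=t-s$ and $|\nabla\psi|\le1/\ell$. Put $\ell_j=2^{-j}\ell$, $t_j=t-\ell_j^2$, $v_j=P(t_j,s)^\psi f$, and
$$e_j=\big(P(t_{j+1},t_j)-T_t(t_{j+1}-t_j)\big)^\psi v_j.$$
By (17), $|e_j|_{\ell_j}\le C\ell_j^\varepsilon|v_j|_{\ell_j}$. Telescoping gives
$$v_n=T_t(t_n-s)^\psi f+\sum_{j<n}T_t(t_n-t_{j+1})^\psi e_j.$$
Apply (18) to every term except $e_{n-1}$, which is estimated directly. We get
$$|v_n|_{\ell_n}\le C|f|_\ell+C\sum_{j<n}\ell_j^\varepsilon|v_j|_{\ell_j}.$$
The discrete Gronwall lemma gives $|v_n|_{\ell_n}\le C|f|_\ell$.

By (17), $T_t(\ell_n^2)^\psi v_n\to P(t,s)^\psi f$ in $L^2$. Hence
$$(P(t,s)-T_t(t-s))^\psi f=\sum_{j\ge0}T_t(\ell_j^2/4)^\psi e_j.\tag{19}$$
The $j$-th term has supremum norm at most $C\ell_j^\varepsilon|f|_\ell$. For $\psi=0$, its $C^\kappa$ seminorm is at most $C\ell_j^{\varepsilon-\kappa}|f|_\ell$. Taking $\kappa<\varepsilon$ proves the Hölder estimate. We also obtain
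$$\|(P(t,s)-T_t(t-s))^\psi\|_{2\to\infty}+\|(P(t,s)-T_s(t-s))^\psi\|_{1\to2}\le C\ell^{\varepsilon-d/2}.\tag{20}$$
The first bound comes from (19). The second comes from the same argument for the transposed operators in reversed time, since they also satisfy (17) and (18).

**Step 3: Gaussian bounds.** Let $|\nabla\psi|\le\lambda$, and divide $[s,t]$ into $n=2+\lfloor\lambda^2(t-s)\rfloor$ equal pieces. Use (20) on the first and last pieces and Step 1 on the others:
$$\|P(t,s)^\psi\|_{1\to\infty}\le C^n\Big(\frac n{t-s}\Big)^{d/2}\le C(t-s)^{-d/2}e^{C\lambda^2(t-s)}.$$
So $P(t,s)$ has a kernel. Taking $\psi=\lambda\operatorname{dist}(\cdot,y_0)$, with $y_0$ in a countable dense set, and optimising in $\lambda$ gives the upper bound.

Let $m=(s+t)/2$. By (20), $p$ differs from the kernel of $T_t(t-m)T_s(m-s)$ by at most $C\ell^{\varepsilon-d}$. The latter kernel is at least $c\ell^{-d}$ where $\operatorname{dist}(x,y)\le\ell$. Thus $p\ge c\ell^{-d}/2$ there, provided $\ell$ is below a fixed $\ell_0$. Chain this bound along a geodesic in $n\simeq\ell_0^{-2}+\operatorname{dist}(x,y)^2/(t-s)$ steps, using positivity, as in [FS]. This gives the lower bound. ∎

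## 5. Proof of Theorem 3

We construct the coefficients together with an exact monotone solution $y$, and then use $y$ as a coordinate.

### Step 1: choice of scales

Put $\mu_k=\mu(4^{-k})$, $\alpha_k=\alpha(4^{-k})$ and $s_k=2^k\mu_k\alpha_k$. Since (D) fails, $\sum s_k=\infty$.

We claim there is a set $\mathcal G\subset\mathbb N$ with $\sum_{\mathcal G}s_k=\infty$ along which $\mu_k,\alpha_k$ decrease at least geometrically and $2^k\mu_k,2^k\alpha_k$ increase at least geometrically.

If $\limsup s_k>0$, a sufficiently sparse subsequence works, because $2^k\mu_k=s_k/\alpha_k$ and $2^k\alpha_k=s_k/\mu_k$.

Otherwise, let $\gamma\le1/3$ be a common regularity exponent, or $\gamma=1/3$ if $\mu=\alpha$. Define
$$\mathcal G=\{k:\ s_j\le2^{\gamma|j-k|}s_k\text{ for all }j\}.$$
For each $i$, a maximiser $k$ of $2^{-\gamma|i-k|}s_k$ belongs to $\mathcal G$ and satisfies $s_i\le2^{-\gamma|i-k|}s_k$. So $\sum_{\mathcal G}s_k=\infty$. For $j<k$ in $\mathcal G$, the ratio $s_k/s_j$ lies between $2^{-\gamma(k-j)}$ and $2^{\gamma(k-j)}$. In the regular case the claim follows from $\mu_k/\mu_j,\ \alpha_k/\alpha_j\le4^{-\gamma(k-j)}$. If $\mu=\alpha$, it follows from $\mu_k=(2^{-k}s_k)^{1/2}$.

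Summing geometric series on both sides of $4^kh=1$ now gives
$$\sum_{k\in\mathcal G}\alpha_k\min(1,4^kh)\le C\alpha(h),\quad\text{and likewise for }\mu.\tag{21}$$

### Step 2: generating a prescribed drift

Let $I_m=[2^{-m-1},2^{-m}]$ for $m\ge0$. For functions on $I_m\times[-\pi,\pi]$ define
$$\|E\|_{\alpha,m}=\sup|E|+\sup_{t\ne s,\ x}\frac{|E(t,x)-E(s,x)|}{\alpha(|t-s|)}.$$

**Lemma 8.** Let $F,G_1,G_2$ be smooth on $(0,1]\times\mathbb T$, with $F$ odd in $x$, and let $\eta_m>0$ be arbitrary. There are smooth functions $\xi,\zeta$ on $(0,1]\times\mathbb T$, odd in $x$, such that for all $m$,
$$\|\xi_x\|_{\mu,m}+\|\zeta_x\|_{\alpha,m}+\Big\|\int_0^x(G_1\xi_x+G_2\zeta_t+\xi_x\zeta_t-F)\Big\|_{\alpha,m}\le\eta_m.$$
If $\mu=\alpha$, then $\xi=\zeta$.

*Proof.* Choose smooth functions $\chi_n(t)$ with $\sum_n\chi_n^2=1$ on $(0,1]$, such that $\chi_n=0$ on $I_m$ unless $|n-m|\le1$. Choose disjoint finite sets $K_n\subset\mathcal G$, and define $\delta_n>0$ by $\delta_n^2\sum_{k\in K_n}s_k=2$. Since the series diverges, each $\delta_n\le1$ can be made as small as we wish.

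For $k\in K_n$, put $p=\delta_n\chi_n(t)$, $q=pF$, and
$$W_k=p\sin(2^kx)\cos(4^kt)+q\cos(2^kx)\sin(4^kt).$$
Define the locally finite sums
$$\xi=\sum_k2^{-k}\mu_kW_k,\qquad\zeta=\sum_k2^{-k}\alpha_kW_k.$$

Fix $m$ and let $\delta=\max_{|n-m|\le1}\delta_n$. Write $E=O_k(c)$ if $|E|+4^{-k}|E_t|\le C_m\delta c$ on $I_m\times[-\pi,\pi]$, with $C_m$ independent of $k$ and of the choice of the sets $K_n$. By (21),
$$\Big\|\sum_kO_k(\alpha_k)\Big\|_{\alpha,m}\le C_m\delta,$$
and likewise for $\mu$. This bounds $\xi_x$ and $\zeta_x$.

The $k$-th terms of $\xi_x$ and $\zeta_t$ are waves of spatial frequency $\pm2^k$ and temporal frequency $\pm4^k$. Their amplitudes are smooth, of size $\delta\mu_k$ and $\delta2^k\alpha_k$ respectively. By integration by parts, $\int_0^x$ gains the inverse of the spatial frequency. We treat the three kinds of terms in turn.

*Linear terms.* These contribute $O_k(2^{-k}\mu_k+\alpha_k)=O_k(\alpha_k)$, since $2^k\alpha_k$ is bounded below on $\mathcal G$.

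*Off-diagonal products.* For $j\ne k$, the product of the $j$-th term of $\xi_x$ and the $k$-th term of $\zeta_t$ has spatial frequencies of size at least $2^{l-1}$, where $l=\max(j,k)$. For fixed $l$, these products contribute
$$O_l\Big(\alpha_l\sum_{j<l}\mu_j+\mu_l2^{-l}\sum_{k<l}2^k\alpha_k\Big)=O_l(\alpha_l),$$
with both sums taken over $\mathcal G$.

*Diagonal products.* With $X=2^{k+1}x$ and $T=2\cdot4^kt$, direct multiplication gives
$$4^{-k}\mu_k\alpha_k\,\partial_xW_k\,\partial_tW_k=s_k\Big(\frac{pq}2+\frac{pq}2\cos X\cos T-\frac{p^2+q^2}4\sin X\sin T\Big)+O_k(\mu_k\alpha_k).$$
The oscillating terms integrate to $O_k(\mu_k\alpha_k)$. The terms $s_kpq/2$ sum to $\sum_n\chi_n^2F=F$.

So the quantity in the lemma is at most $C_m\delta$. Each $\delta_n$ is subject to at most three smallness conditions, and these can be met. ∎

### Step 3: the coefficients

Let $L(t)=\log(e^2/t)$ and $r=1-1/L(t)$, and put
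$$\bar y(t,x)=\int_0^x\frac{1-r^2}{1-2r\cos x'+r^2}\,dx'.$$
This function is odd in $x$, and $\bar y(t,x+2\pi)=\bar y(t,x)+2\pi$. Also $0<\bar y_x\le2L$, and $\bar y_x\to0$ as $t\to0$, locally uniformly on $0<x<2\pi$. Set $y=\bar y+\zeta$, with $\zeta$ supplied by Lemma 8 as follows.

*If $\mu\ne\alpha$*, take $F=\bar y_{xx}-\bar y_t$, $G_1=\bar y_t$ and $G_2=1$. Define
$$\rho=1+\xi_x,\qquad J=\bar y_x(t,0)+\int_0^x\rho y_t,\qquad a=J/y_x.$$
Then $J-\bar y_x$ is exactly the integral in Lemma 8.

*If $\mu=\alpha$*, take $F=\bar y_x(\bar y_{xx}-\bar y_t)$, $G_1=\bar y_t$ and $G_2=\bar y_x$. Define
$$J=\Big(\bar y_x(t,0)^2+2\int_0^xy_xy_t\Big)^{1/2},\qquad\rho=y_x/J,\qquad a=1/\rho.$$
Then $J^2-\bar y_x^2$ is twice the integral in Lemma 8.

In both cases the integrand defining $J$ is odd and periodic, so $J$ is periodic. On each $I_m$ the smooth function $\bar y_x$ has a positive lower bound. We can therefore choose $\eta_m$ so small that $J>0$, that $\bar y_x/2\le y_x\le2\bar y_x$, and that
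$$\|\rho-1\|_{\mu,m}+\|a-1\|_{\alpha,m}\le2^{-m-1}\eta.$$
Put $\rho=a=1$ at $t=0$. Summing over $m$ gives the required bounds and moduli on $[0,1]$.

In both cases $ay_x=J$ and $J_x=\rho y_t$. Thus
$$\rho y_t=(ay_x)_x\qquad(t>0).\tag{22}$$

### Step 4: the solutions

Each $y(t,\cdot)$ is a diffeomorphism of $\mathbb T$ fixing $0$ and $\pi$. Since $y_x\le2\bar y_x$, we have $y(t,x)\to\pi$ as $t\to0$ for $0<x<2\pi$.

By (22), $v(t,x)=Z(t,y(t,x))$ solves $\rho v_t=(av_x)_x$ precisely when
$$Z_t=c\,Z_{yy},\qquad\text{where }c(t,y(t,x))=ay_x^2/\rho.$$
The coefficient $c$ is smooth and positive for $t>0$, and $c\le CL^2$.

Solve this equation from time $\delta$ with initial value $1+\cos y$. The maximum principle, applied to $Z$, $Z_y$ and $Z-1-\cos y$, gives
$$0\le Z\le2,\qquad|Z_y|\le1,\qquad|Z(t,y)-1-\cos y|\le C\int_0^tL^2.$$
By interior estimates, a subsequence converges as $\delta\to0$ to a smooth solution on $t>0$ with the same bounds.

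The resulting $v$ satisfies $0\le v\le2$ and $|v_x|\le4L(t)$. As $t\to0$, we have $v(t,x)\to0$ for $x\ne0$, while $v(t,0)\to2$. So $v$ is nonzero, but $v(t)\to0$ in every $L^p$ with $p<\infty$. Being classical for $t>0$, it is a solution in our sense. This proves (a).

For (b), apply (a) to the pair $(\alpha,\mu)$ with $\eta/4$ in place of $\eta$, obtaining $\hat\rho,\hat a,v$. Set $\rho=1/\hat a$, $a=1/\hat\rho$ and $u=\hat av_x$. Then $(\rho u)_t=(au_x)_x$, $|u|\le CL$, and $\rho u=v_x\to0$ in $H^{-1}$ as $t\to0$. Also $u\ne0$, because $v(t,\cdot)$ is not constant for small $t$.

For (c), use the coefficients $\rho(1-t)$ and $a(1-t)$ from (a). The solution with $u(0)=1$ is smooth for $t<1$, and
$$\int_{\mathbb T}\rho(1-t)\,u(t)\,v(1-t)\,dx$$
is constant in time. The constant is positive, since $v(1)>0$ by the strong maximum principle. As $\|v(1-t)\|_{L^{p'}}\to0$, Hölder's inequality gives $\|u(t)\|_{L^p}\to\infty$ for every $p>1$. ∎

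## 6. Proof of Theorem 4

**A substitute for the transport theorem.** Let $M$ satisfy the hypotheses on all of $\mathbb R$. Let $z\in L^2(\mathbb R;V)$ with $w=Mz\in H^1(\mathbb R;V^*)$. Write
$$n_0=\|z\|_{L^2(H)},\qquad n_1=\|z\|_{L^2(V)},\qquad n_2^2=n_1(n_1+\|w'\|_{L^2(V^*)}).$$
We claim that
$$\Big|\int_{\mathbb R}\langle w',z\rangle\Big|\le Cn_0n_2.\tag{23}$$

Let $\delta_hz=z(\cdot+h)-z$ for $h\le1$. Pairing $\delta_hw=M(\cdot+h)\delta_hz+(\delta_hM)z$ with $\delta_hz$ gives $\|\delta_hz\|_{L^2(H)}\le Ch^{1/2}n_2$. By the symmetry of $M$,
$$\frac1{2h}\int\langle w(t+h)-w(t-h),z(t)\rangle\,dt=\frac1{2h}\int\langle\delta_hM(t)\,z(t+h),z(t)\rangle\,dt.$$
The left side tends to $\int\langle w',z\rangle$ as $h\to0$. The right side differs from
$$Y(h)=\frac1{2h}\int\langle(\delta_hM)z,z\rangle$$
by at most $Ch^{\theta-1/2}n_0n_2$. Writing $\delta_{2h}M=\delta_hM+\delta_hM(\cdot+h)$ and shifting the variable shows that $|Y(2h)-Y(h)|$ obeys the same bound. Since $|Y(1)|\le Cn_0^2$, summing over dyadic $h$ proves (23).

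**The estimate.** Let $u$ be a solution as in the theorem. For almost every $t_1<1$ we have $(Mu)(t_1)\in H^*$; fix such a $t_1$. Outside $[0,t_1]$, freeze $M$, set $B=0$, and let $A$ be the Riesz map of $V$. Continue $u$ beyond $t_1$ by the homogeneous autonomous equation. Extend it to $t<0$ by reflecting the autonomous solution with initial value $u_0$ and cutting it off to $[-1,0]$.

Then $z=e^{-\lambda t}u$ solves $(Mz)'+\lambda Mz+Az+B^*z=g$ on $\mathbb R$, where
$$G:=\|g\|_{L^2(V^*)}\le C_\lambda(\|u_0\|_H+\|f\|_{L^2(V^*)}).$$
Testing with $z$ and using (23) gives
$$\nu\lambda n_0^2+\nu n_1^2\le Gn_1+Cn_0n_1^{1/2}(n_1+\lambda n_0+G)^{1/2}\le\tfrac\nu2n_1^2+C(1+\lambda^{2/3})n_0^2+CG^2.$$
For large $\lambda$ we get $n_1\le CG$. Letting $t_1\to1$ proves the estimate, and hence uniqueness. The estimate applies uniformly to the Galerkin solutions, and a weak limit of these gives existence.

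**Failure at $\theta=1/2$.** On $\mathbb T$ put
$$u=1+\sum_{k\ge2}2^{-k}\sin(2^kx+4^kt),\qquad w=1+\sum_{k\ge2}2^{-k}\cos(2^kx+4^kt),\qquad\rho=\frac wu.$$
Then $1/3\le\rho\le3$, $\rho\in C^{1/2}([0,1];L^\infty)$, and $(\rho u)_t=u_{xx}$. Since $A$ is constant, $u$ is a solution in our sense. Condition (D) holds with $\mu(h)=Ch^{1/2}$ and $\alpha(h)=h$, so by Theorem 1, $u$ is the only solution with its initial value. But $u(t)\notin H^1$ for every $t$. ∎
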